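\documentclass[12pt,reqno]{article}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sums of linear images are minimized by subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if injective linear maps $L_1,\ldots,L_k$ over any field satisfy $\dim(L_1U+\ldots+L_kU)\geq\theta\dim U$ for all subspaces $U$ of dimension $O_\eps(\log|A|)$, then
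$$|L_1A+\ldots+L_kA|\geq |A|^{\theta-\eps}.$$
In groups of bounded exponent we also show that the asymptotic minimum of $|L_1A+\ldots+L_kA|/|A|$ is attained by subgroups, with a power saving in the error term. As a consequence we obtain sharp lower bounds for sums of dilates in every field of positive characteristic.
\end{abstract}

\section{Introduction}

Let $G$ and $G'$ be abelian groups and let $L=(L_1,\ldots,L_k)$ be a tuple of homomorphisms from $G$ to $G'$. For $A\subset G$ we write
$$L(A)=L_1A+\ldots+L_kA=\{L_1a_1+\ldots+L_ka_k : a_i\in A\}.$$
When $G$ is a field and $L_i$ is multiplication by $\lambda_i$, this is the sum of dilates $\lambda_1\cdot A+\ldots+\lambda_k\cdot A$. If $U$ is a subgroup then so is $L(U)$, and finding its size is a problem of algebra. We prove two theorems which say that this special case governs the general one. The first concerns the multiplicative constant.

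\begin{thm}\label{const}
Suppose that $mG=0$ for a positive integer $m$, and that $L_1,\ldots,L_k$ are injective, where $k\geq2$. Let $A\subset G$ be finite and nonempty, and let $K\geq2$ and $R\geq1$. If $|L(U)|\geq K|U|$ for every subgroup $U$ with $|A|/R\leq|U|\leq R|A|$, then
$$|L(A)|\geq K^{1-\eps}|A|,\qquad \eps=3R^{-c/\log K},$$
where $c>0$ depends only on $m$.
\end{thm}

In particular, suppose that $G$ is infinite and that $K=\liminf|L(U)|/|U|$, taken over finite subgroups with $|U|\to\infty$, is finite. These ratios are integers, so they are at least $K$ once $|U|\geq u_0$, say. Taking $R=|A|/u_0$ gives
\begin{equation}\label{power}
|L(A)|\geq K|A|-O(|A|^{1-c'})
\end{equation}
for all finite $A\subset G$, where $c'>0$ depends only on $m$ and $K$. (The case $K=1$ is trivial.) By its definition, $K$ cannot be increased. No irreducibility, coprimality or commutativity is assumed.

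Our second theorem concerns the exponent, and it holds in every characteristic. We say that a tuple of linear maps \emph{$\theta$-expands} a subspace $U$ if $\dim L(U)\geq\theta\dim U$.

\begin{thm}\label{expo}
Let $1\leq\theta\leq k$ and $\eps>0$. Let $L_1,\ldots,L_k:G\to G'$ be injective linear maps between vector spaces over a field $F$, and let $A\subset G$ be finite and nonempty. If $L$ $\theta$-expands every subspace of dimension at most $C\log|A|$, then
$$|L(A)|\geq|A|^{\theta-\eps}.$$
Here $C$ depends only on $k$, $\theta$, $\eps$ and the characteristic of $F$.
\end{thm}

Thus a dimension expander expands arbitrary sets, with the same exponent. To see that $\theta$ is the right exponent, take $A$ to be a subspace if $F=\F_p$, and a large box inside a subspace if $F=\Q$. Here is one application.

\begin{cor}\label{random}
Let $k\geq3$, $0<\eps<1$, and let $p$ be prime. There is $c>0$ for which the following holds with probability tending to $1$ as $d\to\infty$. If $L_1,\ldots,L_k$ are independent uniform elements of $GL_d(\F_p)$, then
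$$|L_1A+\ldots+L_kA|\geq|A|^{k-1-\eps}$$
for every $A\subset\F_p^d$ with $|A|\leq e^{cd}$. The same bound holds for every $A\subset\Z^d$ with $|A|\leq e^{cd}$ and any lifts of the $L_i$ to integer matrices.
\end{cor}

Over $\F_p$ no tuple does better than $k-1$. Indeed, with $M=L_1^{-1}L_2$, the span $U$ of $v,Mv,\ldots,M^{j-1}v$ has $\dim L(U)\leq(k-1+1/j)\dim U$.

Bukh \cite{Bu} proved that $|\lambda_1\cdot A+\ldots+\lambda_k\cdot A|\geq(|\lambda_1|+\ldots+|\lambda_k|)|A|-o(|A|)$ for coprime integers $\lambda_i$ and $A\subset\Z$. The error term was reduced to a constant by Balog and Shakan \cite{BS} for $k=2$ and by Shakan \cite{Sh} in general. The latter paper asks what happens for algebraic dilates and linear transformations, for transcendental dilates, and in finite fields. In characteristic zero much is now known. The sharp constant for algebraic dilates is due to Krachun and Petrov \cite{KP} for $A+\lambda\cdot A$ with $\lambda$ an algebraic integer, and to Conlon and Lim \cite{CL3} in general. Conlon and Lim \cite{CL2} also found the order of $\log(|A+\lambda\cdot A|/|A|)$ in the extremal case for transcendental $\lambda$. Bukh's conjectured Brunn--Minkowski inequality in $\Z^d$ was reformulated, and proved for two maps, in \cite{CL1}, and Yan \cite{Ya} has recently treated any number of maps.

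Those results concern a fixed $\Z^d$ or a fixed commutative family of complex dilates, where the least exponent is $1$. Theorem \ref{expo} adds nothing there. It addresses the complementary range, in which the dimension is large compared with $\log|A|$. In bounded exponent, the natural tool is the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{G1,G2}. Li and Zhong \cite{LZ} used it to pass from dimension expanders to condensers for general sources. A direct application of that theorem gives only $K^c$ in Theorem \ref{const} and only the exponent $1+c(\theta-1)$ in Theorem \ref{expo}, with a small $c>0$. Our point is that nothing need be lost.

We now return to dilates. Let $\lambda_1,\ldots,\lambda_k$ be nonzero elements of a field $F$ of characteristic $p$, let $\Lambda$ be their span over $\F_p$, and let $\Lambda^j$ be the span of the products of $j$ of them. For large $j$, $\dim\Lambda^j$ is a polynomial in $j$, say with leading term $Dj^r/r!$. Here $r$ is the transcendence degree of $\F_p(\lambda_2/\lambda_1,\ldots,\lambda_k/\lambda_1)$, and the positive integer $D$ is the degree of the projective variety with generic point $[\lambda_1:\ldots:\lambda_k]$. If $r=0$, then $\Lambda^j$ does not expand at all for large $j$. The other cases are as follows.

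\begin{thm}\label{dil}
Let $A\subset F$ be finite and nonempty. If $r=1$, then for some $c>0$,
$$|\lambda_1\cdot A+\ldots+\lambda_k\cdot A|\geq p^D|A|-O(|A|^{1-c}).$$
If $r\geq2$, then as $|A|\to\infty$,
$$\log_p\frac{|\lambda_1\cdot A+\ldots+\lambda_k\cdot A|}{|A|}\geq(1-o(1))\,r\left(\frac{D}{r!}\right)^{1/r}(\log_p|A|)^{1-1/r}.$$
In both cases the sets $A=\Lambda^j$ show that the main term is best possible.
\end{thm}

For example, if the $\lambda_i\in\F_p[t]$ are coprime and their ratios generate $\F_p(t)$, the constant is $\max_i p^{\deg\lambda_i}$. This is the analogue of $|\lambda_1|+\ldots+|\lambda_k|$. For $A\subset\F_p[s,t]$, the least growth of $|A+s\cdot A+t\cdot A|/|A|$ is $p^{(1+o(1))\sqrt{2\log_p|A|}}$.

Theorem \ref{const} also applies to finite fields of fixed characteristic. Let $F=\F_{p^n}$ with $n$ prime, and put $s=\dim\Lambda$. By the theorem of Hou, Leung and Xiang \cite{HLX}, $\dim\Lambda U\geq\min(n,\dim U+s-1)$ for every nonzero $\F_p$-subspace $U$. Write $N=\min(|A|,|F|/|A|)$ and take $R=p^{-k}N$. We obtain
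$$|\lambda_1\cdot A+\ldots+\lambda_k\cdot A|\geq\left(p^{s-1}-O(N^{-c})\right)|A|,$$
with constants depending only on $p$ and $k$. The main term is sharp when the $\lambda_i$ form a geometric progression. Our constants deteriorate with $p$, so we obtain nothing for large prime fields. We have also been unable to match the error term of \cite{Sh}.

\begin{ques}
Can the error term in \eqref{power} be replaced by a constant depending on $L$?
\end{ques}

Our proofs use Ar\i kan's polarization process \cite{Ar} from coding theory. That this process converges to subgroups in a finite abelian group is known \cite{SP,NT}, and Lau and Nair \cite{LN} used a related doubling argument to show that subgroups extremize entropy inequalities of Brascamp--Lieb type. This alone is not enough, since the limiting subgroup may be trivial or very large. The two new steps control its size. For Theorem \ref{const} we combine \cite{G2} with a stopping time. For Theorem \ref{expo} we prove a zero-one law for relative doubling, Proposition \ref{zeroone}, which is valid in all abelian groups. Its proof borrows from \cite{G1,G2} the near independence of row and column sums. It is close in spirit to the work of Cohen and Zakharov \cite{CZ} on sets of moderate doubling in $\F_2^n$.

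\section{Proof of Theorem \ref{const}}

Random variables to which we apply the Shannon entropy $\HH$ or the mutual information $\II$ take finitely many values. Logarithms are natural, and $\xi_S$ denotes a uniform random element of a finite set $S$. The Ruzsa distance is
$$\dd[Y;Z]=\HH(Y-Z)-\tfrac12\HH(Y)-\tfrac12\HH(Z),$$
computed with independent copies of $Y$ and $Z$. We use the following standard facts, for which see \cite{GMT,G2}. The distance is symmetric, satisfies the triangle inequality, does not increase under homomorphisms, and obeys $|\HH(Y)-\HH(Z)|\leq2\dd[Y;Z]$. For independent variables one has $\HH(Y+Z)\geq\HH(Y)$ and the Kaimanovich--Vershik inequality
\begin{equation}\label{KV}
\HH(Y+Z_1+\ldots+Z_n)-\HH(Y)\leq\sum_{i=1}^n\big(\HH(Y+Z_i)-\HH(Y)\big).
\end{equation}

A \emph{source} in $G$ is a pair $\X=(X,W)$ of random variables with $X$ taking values in $G$. We think of $W$ as side information. For any tuple $L$ of homomorphisms on $G$, injective or not, put
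$$h_L(\X)=\HH(L_1X_1+\ldots+L_kX_k\mid W_1,\ldots,W_k),$$
where the $(X_i,W_i)$ are independent copies of $\X$. When $L$ consists of $n$ identity maps we write $h_n$. The entropy and the doubling of $\X$ are
$$h(\X)=h_1(\X),\qquad\sigma(\X)=h_2(\X)-h(\X).$$
Thus $0\leq\sigma\leq h$. We identify a finite set $A$ with the source $\xi_A$, with constant $W$. It has $h=\log|A|$ and $h_L\leq\log|L(A)|$.

With $(X',W')$ an independent copy of $\X$, the two \emph{children} of $\X$ are
$$\X^+=\big(X+X',\,(W,W')\big),\qquad\X^-=\big(X,\,(X+X',W,W')\big).$$
For a word $w$ in the signs $\pm$, the source $\X^w$ is defined by iteration, reading from left to right. The next lemma is a form of the fibring identity of \cite{G1,G2}.

\begin{lem}\label{fib}
Let $(X_i,W_i)$ and $(X_i',W_i')$, $1\leq i\leq k$, be independent copies of $\X$. Put $Y=\sum L_iX_i$ and $Y'=\sum L_iX_i'$, and let $\overline W$ list all the side information. Then
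$$2h_L(\X)-h_L(\X^+)-h_L(\X^-)=\II\big(Y:(X_i+X_i')_{i\leq k}\mid Y+Y',\overline W\big)\geq0.$$
Moreover $h(\X^\pm)=h(\X)\pm\sigma(\X)$ and $\sigma(\X^+)+\sigma(\X^-)\leq2\sigma(\X)$.
\end{lem}
\begin{proof}
By the chain rule,
$$2h_L(\X)=\HH(Y,Y'\mid\overline W)=h_L(\X^+)+\HH(Y\mid Y+Y',\overline W).$$
On the other hand $h_L(\X^-)=\HH(Y\mid(X_i+X_i')_{i\leq k},\overline W)$, and the sums $X_i+X_i'$ determine $Y+Y'$. This proves the identity. The mutual information vanishes for a single identity map, which gives the formula for $h(\X^\pm)$. The case of two identity maps then gives the last claim.
\end{proof}

Choose signs $\omega_1,\omega_2,\ldots$ independently and uniformly, and set $\X_t=\X^{\omega_1\ldots\omega_t}$. By Lemma \ref{fib}, $h(\X_t)$ is a martingale with steps $\pm\sigma(\X_t)$, and every $h_L(\X_t)$ is a nonnegative supermartingale.

Let $X_y$ denote $X$ conditioned on $W=y$. Then $\sigma(\X)$ is the average of $\dd[X_y;-X_{y'}]$ over independent values $y,y'$ of $W$. Fixing a suitable $y'$ and using the triangle inequality, we find a random variable $Y$ with
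\begin{equation}\label{center}
\E_y\,\dd[X_y;Y]\leq\sigma(\X),\qquad\dd[Y;Y]\leq2\sigma(\X).
\end{equation}

\begin{lem}\label{PFR}
Suppose that $mG=0$. For every source $\X$ in $G$ there is a finite subgroup $V$, with quotient map $\pi:G\to G/V$, such that
$$\HH(\pi X\mid W)\leq C_0\,\sigma(\X),\qquad\big|\log|V|-h(\X)\big|\leq C_0\,\sigma(\X),$$
where $C_0$ depends only on $m$. Furthermore, for every $k$-tuple $L$,
\begin{equation}\label{crude}
h_L(\X)\geq\log|L(V)|-2kC_0\,\sigma(\X).
\end{equation}
\end{lem}
\begin{proof}
Theorem 1.3 of \cite{G2} states that for any $G$-valued $Y$ there is a finite subgroup $V$ with $\dd[Y;\xi_V]=O(m^3\dd[Y;Y])$. Applying it to the variable in \eqref{center} gives $\E_y\,\dd[X_y;\xi_V]=O(m^3\sigma(\X))$. Now
$$\dd[X_y;\xi_V]=\HH(\pi X_y)+\tfrac12\big(\log|V|-\HH(X_y)\big),$$
so both $|\log|V|-\HH(X_y)|$ and $\HH(\pi X_y)$ are at most $2\dd[X_y;\xi_V]$. Averaging over $y$ proves the first two claims.

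For \eqref{crude}, condition on all the $W_i$ and $\pi X_i$. Then $(X_1,\ldots,X_k)$ lies in a coset of $V^k$, and its conditional entropy is
$$k\big(h(\X)-\HH(\pi X\mid W)\big)\geq k\log|V|-2kC_0\,\sigma(\X).$$
On such a coset, the map $(x_i)\mapsto\sum L_ix_i$ has fibers of size $|V|^k/|L(V)|$. The claim follows.
\end{proof}

The next proposition replaces a source by a random subgroup, and the same one works for all $L$.

\begin{prop}\label{polar}
Let $G$ be finite with $mG=0$, and let $\X$ be a source in $G$. There is a random subgroup $U$, determined by the signs $\omega_t$, such that for every $L$ we have almost surely
$$\lim_{t\to\infty}h(\X_t)=\log|U|,\qquad\lim_{t\to\infty}h_L(\X_t)\geq\log|L(U)|.$$
Moreover, with $C_1=4C_0$,
$$\E\log|U|=h(\X),\qquad\E\log|L(U)|\leq h_L(\X),\qquad\E\big|\log|U|-h(\X)\big|\leq C_1\sigma(\X).$$
\end{prop}
\begin{proof}
Both limits exist almost surely by the martingale convergence theorem. In particular the step size $\sigma(\X_t)$ tends to zero. Let $V_t$ be a subgroup given by Lemma \ref{PFR} for $\X_t$. Fix an ordering of the subgroups of $G$, and let $U$ be the first one which equals $V_t$ for infinitely many $t$. Passing to the limit in Lemma \ref{PFR} along these $t$ gives the two limit statements. The first two expectations follow from bounded convergence and Fatou's lemma.

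Now let $V$ and $\pi$ be given by Lemma \ref{PFR} for $\X$ itself. Taking $L$ to be the single map $\pi$, we get $\E\log|\pi U|\leq\HH(\pi X\mid W)\leq C_0\sigma(\X)$. Since $|U|\leq|V||\pi U|$, we have
$$\log|U|-h(\X)\leq C_0\,\sigma(\X)+\log|\pi U|.$$
The positive part of the left side therefore has mean at most $2C_0\sigma(\X)$. The left side has mean zero, so the same holds for its negative part.
\end{proof}

We can now describe the proof of Theorem \ref{const}. We run the process from $A$ and stop it if $h_L-h$ ever reaches $\log K$. Until then the doubling is $O(\log K)$, so the entropy is exponentially unlikely to travel far. If we never stop, then with high probability we converge to a subgroup to which the hypothesis applies.

\begin{proof}[Proof of Theorem \ref{const}]
Replacing $G$ by the subgroup generated by $A$, we may assume that $G$ is finite. Let $\X$ be the source $\xi_A$, let $U$ be as in Proposition \ref{polar}, and write
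$$\kappa=\log K,\qquad M_t=h(\X_t),\qquad\Delta_t=h_L(\X_t)-h(\X_t).$$
As $L_1$ is injective, $\Delta_t$ is a nonnegative supermartingale. Also $\Delta_0\leq\log(|L(A)|/|A|)$.

For any source, apply \eqref{KV} conditionally on the side information, with $Y=L_1X_1$, $Z_1=L_2X_2$ and $Z_2=L_2X_3$. Since $L_1$ and $L_2$ are injective, this gives $h_2\leq h+2(h_L-h)$. Hence
\begin{equation}\label{step}
\sigma(\X_t)\leq2\Delta_t.
\end{equation}

Let $\tau$ be the first time that $\Delta_t\geq\kappa$, with $\tau=\infty$ if there is none. Let $\mathcal B$ be the event that $\tau=\infty$ and $|\log|U|-M_0|>\log R$. Outside $\mathcal B$, the stopped process $\Delta_{\min(t,\tau)}$ has limit at least $\kappa$. This is clear if $\tau<\infty$, and otherwise it follows from Proposition \ref{polar} and the hypothesis on subgroups. By Fatou's lemma,
\begin{equation}\label{stop}
\Delta_0\geq\kappa\,(1-\PP(\mathcal B)).
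\end{equation}

To bound $\PP(\mathcal B)$, let $\nu_0=0$, and let $\nu_{j+1}$ be the first $t>\nu_j$ with $|M_t-M_{\nu_j}|\geq6C_1\kappa$, or $\infty$ if there is none. Condition on the signs up to time $\nu_j$, and suppose that $\nu_j<\tau$. By \eqref{step} and Proposition \ref{polar} applied to $\X_{\nu_j}$, the conditional mean of $|\lim M_t-M_{\nu_j}|$ is at most $2C_1\kappa$. Doob's maximal inequality shows that $\nu_{j+1}$ is finite with conditional probability at most $1/3$. Therefore $\PP(\nu_j<\tau)\leq3^{-j}$.

Put $b=6C_1+2$. If $\tau=\infty$, every step of $M_t$ has size at most $2\kappa$ by \eqref{step}. If also $\nu_j=\infty$, it follows that $|\log|U|-M_0|\leq jb\kappa$. So with $j=\lfloor\log R/(b\kappa)\rfloor$, the event $\mathcal B$ implies $\nu_j<\tau$, and
$$\PP(\mathcal B)\leq3^{-j}\leq3R^{-1/(b\kappa)}.$$
Together with \eqref{stop}, this proves the theorem with $c=1/b$.
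\end{proof}

\section{Proof of Theorem \ref{expo}}

When the doubling is comparable to the entropy, Lemma \ref{PFR} says nothing, and a different argument is needed. We begin with some linear algebra. Throughout, $F_0$ is a prime field, that is, $\Q$ or $\F_p$.

\begin{lem}\label{field}
Suppose that a tuple $L$ of linear maps $F_0^a\to F_0^b$ $\theta$-expands every subspace. Then the same is true after extending scalars to any field containing $F_0$. If $F_0=\Q$ and the matrices are integral, it is also true of their reductions modulo all large primes.
\end{lem}
\begin{proof}
For subspaces $U$ of $\overline{F_0}^{\,a}$, let $f(U)=\dim L(U)-\theta\dim U$. Since $L(U+U')=L(U)+L(U')$ and $L(U\cap U')\subset L(U)\cap L(U')$, we have
$$f(U+U')+f(U\cap U')\leq f(U)+f(U').$$
So the minimizers of $f$ are closed under addition, and there is a largest one. It is Galois invariant and hence defined over $F_0$. Thus $f\geq0$, which is the claim for $\overline{F_0}$.

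The claim is a first-order statement about the field, involving only finitely many pairs of dimensions. By the Lefschetz principle it holds in every algebraically closed field containing $F_0$, and, when $F_0=\Q$, in $\overline{\F_\ell}$ for all large primes $\ell$. It then holds in their subfields too.
\end{proof}

It is enough to prove Theorem \ref{expo} over $F_0$. To see this, suppose that $L$ $\theta$-expands all $F$-subspaces of dimension at most $M$. Among nonzero $F_0$-subspaces of dimension at most $M$, choose $U$ to minimize $\theta'=\dim_{F_0}L(U)/\dim_{F_0}U$. Let $N$ be the kernel of the multiplication map $U\otimes_{F_0}F\to FU$. By Lemma \ref{field}, the subspace $(L\otimes1)(N)$ of $L(U)\otimes_{F_0}F$ has dimension at least $\theta'\dim_FN$. It lies in the kernel of the surjection $L(U)\otimes_{F_0}F\to L(FU)$. Hence
$$\dim_FL(FU)\leq\theta'\dim_{F_0}U-\theta'\dim_FN=\theta'\dim_FFU,$$
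and so $\theta'\geq\theta$. From now on $F=F_0$.

\begin{lem}\label{local}
Let $V$ be a finite-dimensional subspace, and suppose that $L$ $\theta$-expands every subspace of $V$. If $\X=(X,W)$ is a source in which $W$ determines $X$ modulo $V$, then $h_L(\X)\geq\theta h(\X)$.
\end{lem}
\begin{proof}
Subtracting a function of $W$ from $X$ changes neither side, so we may assume that $X\in V$. Over $\F_p$, Proposition \ref{polar} gives
$$h_L(\X)\geq\E\log|L(U)|\geq\theta\,\E\log|U|=\theta h(\X).$$
Over $\Q$, choose bases of $V$ and $L(V)$, and clear denominators in $X$ and in the matrices. Reduce modulo a prime so large that Lemma \ref{field} applies and that the values of $X$ remain distinct. This preserves $h$ and does not increase $h_L$, so the first case applies.
\end{proof}

\begin{lem}\label{weak}
For every source $\X$ in an $F_0$-vector space there is a subspace $V$, with quotient map $\pi$, such that
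$$\dim V\leq C_2(h(\X)+1),\qquad\HH(\pi X\mid W)\leq C_2(\sigma(\X)+1),$$
where $C_2$ depends only on $F_0$.
\end{lem}
\begin{proof}
For $\F_p$ this follows from Lemma \ref{PFR}. For $\Q$, write $\sigma=\sigma(\X)$ and take $Y$ as in \eqref{center}. Proposition 1.2 of \cite{GMT} provides a finite set $S$ with
$$\dd[\xi_S;Y]\leq6\dd[Y;Y]+\log2,\qquad|S-S|\leq4e^{12\dd[Y;Y]}|S|.$$
By the Pl\"unnecke--Ruzsa inequality, $|S+S|\leq K|S|$ for some $K\geq2$ with $\log K=O(\sigma+1)$. The weak polynomial Freiman--Ruzsa theorem for $\Z^n$ \cite[Theorem 1.3]{G1} then gives $S'\subset S$, of size at least $K^{-O(1)}|S|$, lying in a coset of a subspace $V$ of dimension $O(\log K)$. As $S+S'$ contains $|\pi S|$ disjoint translates of $S'$, we have $|\pi S|\leq K^{O(1)}$. Finally
$$\HH(\pi X_y)\leq\HH(\pi\xi_S)+2\dd[X_y;\xi_S]\leq\log|\pi S|+2\dd[X_y;Y]+2\dd[Y;\xi_S].$$
Averaging over $y$ and using $\sigma\leq h(\X)$ finishes the proof.
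\end{proof}

Here is the plan. We choose a sequence of counterexamples which minimizes first $h_L/h$ and then $\sigma/h$. Minimality forces all descendants to share the same limiting value $\delta$ of $\sigma/h$. There are three cases:
\begin{itemize}
\item[(i)] If $\delta=0$, the source nearly lies in a small subspace, and Lemma \ref{local} applies.
\item[(ii)] If $\delta=1$, the source behaves like a dissociated set, and \eqref{KV} gives the exponent $k$.
\item[(iii)] The case $0<\delta<1$ is ruled out by the next proposition.
\end{itemize}
In what follows we suppress the index of a sequence of sources, and $o(1)$ refers to the limit along the sequence.

\begin{prop}\label{zeroone}
Let $0<\delta<1$. There is no sequence of sources $\X$, in any abelian groups, such that $h(\X)>0$ and
$$\sigma(\X^w)=(\delta+o(1))\,h(\X^w)\quad\text{for every fixed word }w.$$
\end{prop}
\begin{proof}
Suppose that there is one. By Lemma \ref{fib}, if $w$ has $a$ plus signs and $b$ minus signs, then
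\begin{equation}\label{station}
h(\X^w)=(1+o(1))(1+\delta)^a(1-\delta)^b\,h(\X).
\end{equation}
Fix a large integer $t$ and put $N=2^t$. Take independent copies $(X_x,W_x)$ of $\X$ indexed by $x\in\{0,1\}^N$, and let
$$\overline W=(W_x)_x,\qquad S=\sum_xX_x,\qquad T=(S,\overline W),\qquad Z_j=\sum_{x:\,x_j=1}X_x\quad(1\leq j\leq N).$$
Each $(Z_j,T)$ is a copy of the source $\ZZ=\X^{+\ldots+-}$, where there are $N-1$ plus signs. Write $z=h(\ZZ)$ and $Z=(Z_1,\ldots,Z_N)$. By \eqref{station},
$$\HH(S\mid\overline W)=(\gamma+o(1))z,\qquad\gamma=\frac{1+\delta}{1-\delta}.$$
We shall show that the $Z_j$ are nearly independent given $T$, although their subset sums have small entropy.

Fix $j$, and pair each $x$ with the point which differs from it in coordinate $j$. Let $\Pi_j$ list the sums of the $X_x$ over these $n=2^{N-1}$ pairs. Lemma \ref{fib}, for $n$ identity maps, gives
$$\II(Z_j:\Pi_j\mid T)=2h_n(\X)-h_n(\X^+)-h_n(\X^-).$$
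For any source, $h_n$ is the entropy of the descendant reached by $N-1$ plus signs. So the right side is $o(z)$ by \eqref{station}. Since $\Pi_j$ determines every $Z_i$ with $i\neq j$, the chain rule yields
\begin{equation}\label{indep}
\HH(Z\mid T)\geq(N-o(1))z.
\end{equation}

Next let $J\subset\{1,\ldots,N\}$. Then $\sum_{j\in J}Z_j=\sum_xc(x)X_x$ for some integers $0\leq c(x)\leq2^t$. Expanding $c(x)$ in binary, we see that this sum is determined by $t+1$ subsums of $S$. Each of them has entropy at most $\HH(S\mid\overline W)$ given $\overline W$. Hence
\begin{equation}\label{binary}
\HH\Big(\sum_{j\in J}Z_j\Bigm|T\Big)\leq(t+1)(\gamma+o(1))z.
\end{equation}

Now take independent copies $(Z_j',T_j')$ of $\ZZ$, $1\leq j\leq N$, independent of everything so far. Put $Z'=(Z_j')_j$ and $T'=(T_j')_j$. We estimate
$$I=\HH(Z\mid T)+\HH(Z'\mid T')-\HH(Z+Z'\mid T,T')$$
in two ways. By subadditivity, the last entropy is at most $Nh(\ZZ^+)=N(1+\delta+o(1))z$. With \eqref{indep} this gives
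\begin{equation}\label{lower}
I\geq N(1-\delta-o(1))z.
\end{equation}

For the upper bound we use Ar\i kan's matrix. This is an $N\times N$ matrix $B$ of zeros and ones, invertible over $\Z$. Its rows are indexed by the words $w$ of length $t$, in lexicographic order with $+$ before $-$. Its key property is that $(BZ')_w$, with side information $T'$ and the earlier coordinates $(BZ')_{<w}$, is a copy of $\ZZ^w$. It is built by induction on $t$: if $(Y_w)$ and $(\widetilde Y_w)$ are the outputs on two independent blocks, the new outputs are $Y_w+\widetilde Y_w$ in position $w+$ and $Y_w$ in position $w-$. The outputs before $w+$ carry the same information as $(Y_{<w},\widetilde Y_{<w})$, which gives the key property.

Set
$$a_w=\HH\big((BZ)_w\mid(BZ)_{<w},T\big),\qquad b_w=\HH\big((BZ')_w\mid(BZ')_{<w},T'\big)=h(\ZZ^w).$$
The chain rule gives $\HH(Z\mid T)=\sum a_w$ and $\HH(Z'\mid T')=\sum b_w$. It also gives
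\begin{align*}
\HH(Z+Z'\mid T,T')&\geq\sum_w\HH\big((BZ)_w+(BZ')_w\mid(BZ)_{<w},(BZ')_{<w},T,T'\big)\\
&\geq\sum_w\max(a_w,b_w),
\end{align*}
because the two summands are independent under this conditioning. Thus $I\leq\sum\min(a_w,b_w)\leq\sum\sqrt{a_wb_w}$. We bound $a_w$ by \eqref{binary} and evaluate $b_w$ by \eqref{station}, to get
$$I\leq(1+o(1))\sqrt{(t+1)\gamma}\,\big(\sqrt{1+\delta}+\sqrt{1-\delta}\big)^tz.$$
Comparing with \eqref{lower} and passing to the limit,
$$1-\delta\leq\sqrt{(t+1)\gamma}\left(\frac{\sqrt{1+\delta}+\sqrt{1-\delta}}{2}\right)^t.$$
The base of the power is less than $1$, so this is false for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expo}]
Fix $F_0$, $k$, $\theta$ and $\eps$. Consider pairs $(L,\X)$, where $L$ is a $k$-tuple of injective linear maps between $F_0$-vector spaces and $\X$ is a source in the domain. Call a pair \emph{$n$-good} if $h(\X)\geq n$ and $L$ $\theta$-expands every subspace of dimension at most $nh(\X)$. Call a sequence of pairs \emph{good} if, for every $n$, all but finitely many of its terms are $n$-good. Let $\Omega\subset[0,k]\times[0,1]$ be the set of limits of
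$$\left(\frac{h_L(\X)}{h(\X)},\frac{\sigma(\X)}{h(\X)}\right)$$
along good sequences. A diagonal argument shows that $\Omega$ is compact.

Suppose that the theorem fails, so that there is a counterexample $(L,A)$ with $C=n$ for each $n$. By Lemma \ref{local}, the span of $A$ has dimension greater than $n\log|A|$, and so $|A|\to\infty$. The pairs $(L,\xi_A)$ therefore form a good sequence with $h_L/h\leq\theta-\eps$. Let $(\alpha,\delta)$ be the lexicographically least point of $\Omega$. Then $\alpha<\theta$. Call a good sequence \emph{extremal} if it has limit $(\alpha,\delta)$, and fix an extremal sequence $(L,\X)$. We abbreviate $h(\X)$ to $h$.

We claim that $(L,\X^+)$ is extremal, and that so is $(L,\X^-)$ if $\delta<1$. These sequences are good, since $h(\X^\pm)=(1\pm\delta+o(1))h$. The minimality of $\alpha$ gives
$$h_L(\X^\pm)\geq\alpha h(\X^\pm)-o(h).$$
This holds trivially for $\X^-$ if $\delta=1$. By Lemma \ref{fib}, the two left sides add up to at most $(2\alpha+o(1))h$, so both inequalities are equalities up to $o(h)$. The minimality of $\delta$ now gives
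$$\sigma(\X^\pm)\geq\delta h(\X^\pm)-o(h),$$
and Lemma \ref{fib} again forces equality up to $o(h)$. This proves the claim.

Suppose first that $\delta=0$. Let $V$ and $\pi$ be given by Lemma \ref{weak}. Far enough along the sequence, $L$ $\theta$-expands all subspaces of $V$, and $\HH(\pi X\mid W)=o(h)$. Applying Lemma \ref{local} to $\X'=(X,(W,\pi X))$, we obtain
$$h_L(\X)\geq h_L(\X')\geq\theta h(\X')=(\theta-o(1))h.$$
This contradicts $\alpha<\theta$.

Suppose next that $\delta=1$. Iterating the claim along plus signs gives $h_n(\X)=(n-o(1))h$ whenever $n$ is a power of two. Let $e_i$ be the entropy of $L_1X_1+\ldots+L_iX_i$ given the side information, with $e_0=0$. Apply \eqref{KV} with $Y=L_1X_1+\ldots+L_{i-1}X_{i-1}$ and with $n$ independent copies of $L_iX$. As $L_i$ is injective,
$$n(e_i-e_{i-1})\geq h_n(\X)-e_{i-1}\geq(n-k-o(1))h.$$
Summing over $i$ gives $\alpha\geq k(1-k/n)$. Letting $n\to\infty$, we get $\alpha\geq k\geq\theta$, again a contradiction.

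Finally, if $0<\delta<1$, the claim shows that $(L,\X^w)$ is extremal for every word $w$. This contradicts Proposition \ref{zeroone}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{random}]
Put $\eta=\eps/2$ and $\theta=k-1-\eta$. First let the $L_i$ be independent uniform $d\times d$ matrices over $\F_p$. Let $1\leq u\leq\eta d/(2k^2)$ and $u'=\lfloor\theta u\rfloor$. If a subspace $U$ of dimension $u$ is not $\theta$-expanded, then $L(U)$ lies in a subspace $U'$ of dimension $u'$. There are at most $p^{d(u+u')}$ pairs $(U,U')$, and each has $L(U)\subset U'$ with probability $p^{-ku(d-u')}$. Since
$$d(u+u')-ku(d-u')\leq-\eta ud+k^2u^2\leq-\eta ud/2,$$
the total probability of failure over all $u$ tends to zero. Each matrix is invertible with probability at least $1/4$, so this remains true if we condition on invertibility. Theorem \ref{expo} now gives the claim for $\F_p^d$.

Integer lifts of the $L_i$ are injective. If $U\subset\Q^d$ is a subspace, the reduction $\overline U$ of $U\cap\Z^d$ has the same dimension as $U$, and $L(\overline U)$ lies in the reduction of $L(U)\cap\Z^d$. So the lifts $\theta$-expand all rational subspaces in the same range of dimensions, and Theorem \ref{expo} applies over $\Q$.
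\end{proof}

\section{Proof of Theorem \ref{dil}}

Dividing by $\lambda_1$, we may assume that $1\in\Lambda$. Dimensions are over $\F_p$, and a product of subspaces means the span of all products. Let $\mathcal O=\bigcup_j\Lambda^j$ be the ring generated by the $\lambda_i$, and let $E$ be its field of fractions. Put
$$g(u)=r\left(D/r!\right)^{1/r}u^{1-1/r}.$$
By Theorem \ref{const}, our task is to estimate $\dim\Lambda U$ for subspaces $U$. We combine linear versions of the Brunn--Minkowski and Pl\"unnecke inequalities. The first uses a valuation in the manner of Kaveh and Khovanskii \cite{KK}, together with a discrete Brunn--Minkowski inequality from \cite{GT}.

\begin{lem}\label{BM}
There is an integer $j_0$ such that all nonzero finite-dimensional subspaces $U,V\subset\mathcal O$ satisfy
$$(\dim\Lambda^{j_0}UV)^{1/r}\geq(\dim U)^{1/r}+(\dim V)^{1/r}.$$
\end{lem}
\begin{proof}
Choose a maximal ideal at which $\mathcal O$ is regular, with residue field $\F_q$, $q=p^e$, and local parameters $t_1,\ldots,t_r\in\mathcal O$. Completion embeds $\mathcal O$ in $\F_q[[t_1,\ldots,t_r]]$. For nonzero $f\in\mathcal O$, let $v(f)\in\Z^r$ be the lexicographically least exponent in $f$, and call its coefficient the leading coefficient. Under multiplication, the values $v$ add and the leading coefficients multiply.

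Write $v(U)$ for the set of values on $U\setminus\{0\}$. For each $a\in v(U)$, the leading coefficients of the elements of $U$ with value $a$, together with $0$, form a subspace of $\F_q$. The dimensions of these subspaces add up to $\dim U$. In particular $\dim U\leq e|v(U)|$.

Fix representatives in $\mathcal O$ of the nonzero residues. Choose $j_0$ so that $\Lambda^{j_0}$ contains their products with all monomials $t^a$, $a\in\{0,1\}^r$. Then in $\Lambda^{j_0}UV$, every value in $v(U)+v(V)+\{0,1\}^r$ occurs with every nonzero leading coefficient. Therefore
$$\dim\Lambda^{j_0}UV\geq e\,\big|v(U)+v(V)+\{0,1\}^r\big|\geq e\left(|v(U)|^{1/r}+|v(V)|^{1/r}\right)^r.$$
The last step is the Brunn--Minkowski inequality for $v(U)+[0,1]^r$ and $v(V)+[0,1]^r$. The lemma follows.
\end{proof}

The next lemma is due to Lecouvey \cite{Le}. We include the proof, which is Petridis's argument \cite{Pe}.

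\begin{lem}\label{Plu}
Let $U\subset\mathcal O$ be a nonzero finite-dimensional subspace with $\dim\Lambda U=\beta\dim U$. Then some nonzero $U'\subset U$ satisfies $\dim\Lambda^jU'\leq\beta^j\dim U'$ for all $j\geq1$.
\end{lem}
\begin{proof}
Choose a nonzero $U'\subset U$ to minimize $\beta'=\dim\Lambda U'/\dim U'$, so that $\beta'\leq\beta$. Let $V$ have basis $f_1,\ldots,f_n$, and let $V_i$ be the span of the first $i$ of these. Put $U_i=\{x\in U':xf_i\in U'V_{i-1}\}$. Then $\dim U'V_i-\dim U'V_{i-1}=\dim U'-\dim U_i$. Since $\Lambda U_if_i\subset\Lambda U'V_{i-1}$, we also have
$$\dim\Lambda U'V_i-\dim\Lambda U'V_{i-1}\leq\dim\Lambda U'-\dim\Lambda U_i\leq\beta'(\dim U'-\dim U_i).$$
Summing over $i$ gives $\dim\Lambda U'V\leq\beta'\dim U'V$. Now take $V=\Lambda^{j-1}$ and use induction on $j$.
\end{proof}

\begin{prop}\label{iso}
If $U\subset F$ is a subspace of dimension $u$, then as $u\to\infty$,
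$$\dim\Lambda U-u\geq(1-o(1))\,g(u).$$
\end{prop}
\begin{proof}
As $E$ is infinite and $U$ is finite, some $E$-linear map $F\to E$ is injective on $U$. Applying it and clearing denominators does not increase $\dim\Lambda U$, so we may assume that $U\subset\mathcal O$. Let $\beta$ and $U'$ be as in Lemma \ref{Plu}. Applying Lemma \ref{BM} to $U'$ and $\Lambda^j$, we find that
$$\beta^{(j+j_0)/r}\geq1+\left(\frac{\dim\Lambda^j}{\dim U'}\right)^{1/r}\geq1+\left(\frac{\dim\Lambda^j}{u}\right)^{1/r}.$$
Take logarithms and use $\beta-1\geq\log\beta$. For fixed $j$, as $u\to\infty$, this gives
$$\dim\Lambda U-u=(\beta-1)u\geq(1-o(1))\,\frac{r(\dim\Lambda^j)^{1/r}}{j+j_0}\,u^{1-1/r}.$$
The fraction tends to $r(D/r!)^{1/r}$ as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dil}]
Suppose that $r=1$. Then $g(u)=D$. Since dimensions are integers, Proposition \ref{iso} gives $\dim\Lambda U\geq\dim U+D$ for all large $U$. Equality holds for $U=\Lambda^j$ with $j$ large. So \eqref{power} applies with $K=p^D$.

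Suppose that $r\geq2$. Fix $0<\eta<1$ and put $x=\log_p|A|$. For large $x$, Proposition \ref{iso} allows us to apply Theorem \ref{const} with
$$R=|A|^\eta,\qquad\log_pK=(1-\eta)\,g((1-\eta)x).$$
Since $g(x)=o(x)$, we have $\log R/\log K\to\infty$, and so $\eps\to0$. Letting $\eta\to0$ gives the lower bound. Finally, since $\dim\Lambda^j$ is eventually a polynomial in $j$,
$$\dim\Lambda^{j+1}-\dim\Lambda^j=(1+o(1))\frac{Dj^{r-1}}{(r-1)!}=(1+o(1))\,g(\dim\Lambda^j).$$
Thus the sets $A=\Lambda^j$ attain the bound.
\end{proof}

\end{document}
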